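\documentclass[12pt]{article}
\usepackage{amssymb,latexsym,amsmath}
\def\C{\mathbb C}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\E{\mathcal E}
\def\M{\mathcal M}
\def\qed{\hfill$\Box$\vspace{.1in}}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\begin{document}
\sffamily

\title{Poles of a meromorphic function and distinct zeros of its second derivative}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A truncated form of the Gol'dberg conjecture is proved: the distinct poles of a meromorphic function in the plane
are controlled by the \emph{distinct} zeros of its second derivative, with an error term of almost logarithmic size.
The method gives a new proof of the conjecture itself. It also shows that a function of finite lower order $\mu$, whose second
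derivative has $n$ distinct zeros, has at most $C(n+\mu+1)$ distinct poles, where $C$ is an absolute constant.
\end{abstract}

\section{Introduction and results}

Let $f$ be a transcendental meromorphic function on $\C$. Besides the branch points arising from multiple points of $f$, the
inverse function may have transcendental singularities, which correspond to paths tending to infinity on which $f$ has a limit.
When $f$ has finite lower order these are governed by the Denjoy-Carleman-Ahlfors theorem and by a theorem of Bergweiler and Eremenko
\cite{BE,Hin}, and Langley \cite{La18} has obtained versions of both results in which only $f'/f$ is subject to a growth restriction.

A principal use of such theorems, as in \cite[Corollary 1.2]{La18}, is to show that a function whose derivatives have few zeros cannot have many poles.
The first derivative does not suffice for this, as $\tan z$ shows. However, Gol'dberg conjectured (see \cite{EL}) that for $k \geq 2$,
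in the standard notation of \cite{Hay2},
\begin{equation}\label{gold}
\overline N(r,f) \leq N(r, 1/f^{(k)}) + o(T(r,f))
\end{equation}
outside an exceptional set. For poles of multiplicity less than $k$ this follows from work of Frank and Weissenborn \cite{FW}.
The general case was settled by Yamanoi, whose proof uses holomorphic motions and whose theorem includes the following statement.

\begin{thm}[\cite{Ya}]\label{thmY}
Let $f$ be a transcendental meromorphic function in the plane, let $k \geq 2$ and let $\varepsilon > 0$. Then
$(k-1) \overline N(r,f) \leq N(r, 1/f^{(k)}) + \varepsilon T(r,f)$ outside a set of logarithmic density $0$.
\end{thm}

The error term here is too large to decide whether $f$ has finitely many poles when $f^{(k)}$ has finitely many zeros.
Langley proved that this is so for finite order \cite{La03}, by analysing the singularities of the inverse of $f^{(k-1)}$, and later extended the result.

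\begin{thm}[\cite{La09}]\label{thmL}
Let $f$ be meromorphic of finite lower order in the plane, and let $f^{(k)}$ have finitely many zeros, where $k \geq 2$.
If the multiplicity of a pole $\zeta$ of $f$ grows no faster than a power of $|\zeta|$, then $f$ has finitely many poles.
\end{thm}

The closing remark of \cite{La14} suggests, in a more general setting, that the restriction on multiplicities may be inessential, and describes the obstacle to removing it.

The left side of (\ref{gold}) ignores multiplicities, and the question addressed here is whether the right side may ignore them too.
Theorem \ref{thmY} leaves open the possibility that a few zeros of very high multiplicity account for a great many poles.
For $M \in \N$ let $n_M(r,1/F)$ and $N_M(r,1/F)$ be the counting functions in which a zero of $F$ of multiplicity $m$ is counted $\min \{ m, M \}$ times,
so that $M=1$ gives $\overline n$ and $\overline N$. Put
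$$
S(r) = \log r + \log T(r,f) \cdot \log \log ( r T(r,f)) ,
$$
and note that $S(r) = o(T(r,f))$ for every transcendental $f$.

\begin{thm}\label{thm1}
There exists an absolute constant $C$ with the following property. If $f$ is a transcendental meromorphic function in the plane and $k \geq 2$, then
\begin{equation}\label{main}
\overline N(r,f) \leq \left( 1 + \frac CM \right) N_M(r, 1/f^{(k)}) + O( M^3 S(r)) ,
\end{equation}
uniformly for $M \in \N$, as $r \to \infty$ outside a set of finite logarithmic measure. In particular,
\begin{equation}\label{main1}
\overline N(r,f) \leq (1+C) \, \overline N(r, 1/f^{(k)}) + O(S(r)) .
\end{equation}
\end{thm}

For $k=2$ the examples of Section \ref{exa} show that the coefficient of $N_M$ in (\ref{main}) cannot be less than $1$, that it must be at least $2$ when $M=1$,
and that $S(r)$ cannot be replaced by $\log r + o(\log T(r,f))$. The method does not determine the best value of $C$, nor whether the factor $\log\log (rT(r,f))$ is needed,
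and for $k \geq 3$ it does not recover the factor $k-1$ of Theorem \ref{thmY}.

\begin{cor}\label{cor1}
With $f$ and $k$ as in Theorem \ref{thm1},
$$
\overline N(r,f) \leq N(r,1/f^{(k)}) + O \left( N(r,1/f^{(k)})^{3/4} S(r)^{1/4} + S(r) \right)
$$
outside a set of finite logarithmic measure. Hence (\ref{gold}) holds outside such a set.
\end{cor}

To obtain this, take $M$ to be the integer part of $(1 + N(r,1/f^{(k)})/S(r))^{1/4}$.
The next consequence says that the logarithmic derivative of $f^{(k)}$ is controlled by zeros alone, much as if $f$ were entire.

\begin{cor}\label{cor2}
With $f$, $k$ and $C$ as in Theorem \ref{thm1}, the function $F = f^{(k)}$ satisfies
$$
T(r, F'/F) \leq (2+C) \, \overline N(r,1/F) + O(S(r))
$$
outside a set of finite logarithmic measure. If the distinct zeros of $F$ have exponent of convergence at most $\lambda$, and $\log T(r,f) \leq r^{\lambda + o(1)}$,
then the order of $F'/F$ and the exponent of convergence of the distinct poles of $f$ are at most $\lambda$.
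\end{cor}

This is immediate from (\ref{main1}) and the lemma of the logarithmic derivative. When $\lambda < \infty$ it makes the theorems of \cite{La18} on direct and indirect
singularities applicable to $F$, with no separate hypothesis on the poles.

The final result removes the restriction on multiplicities from Theorem \ref{thmL} and makes the conclusion quantitative.

\begin{thm}\label{thm2}
There exists an absolute constant $C$ with the following property. Let $f$ be a meromorphic function in the plane, possibly rational, of finite lower order $\mu$.
Let $k \geq 2$, and suppose that $f^{(k)}$ has $n < \infty$ distinct zeros. Then $f$ has at most $C(n + \mu + 1)$ distinct poles, and so $f^{(k)} = Re^P$
with $R$ rational and $P$ a polynomial.
\end{thm}

The linear dependence on $n$ and $\mu$ is correct for $k=2$, by Example IV. Theorem \ref{thm2} appears to be new even for rational functions,
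for which it bounds the number of distinct poles by $C(n+1)$ regardless of the degree.

The proofs do not use Theorems \ref{thmY} and \ref{thmL}. The restriction of $f'$ to a slightly deformed disc is completed to a branched covering of the sphere,
in which each boundary arc where $f$ is nearly linear gives rise to a single point. These points are marked, as are the zeros of $f''$ of high multiplicity.
By Euler's formula, almost all of any excess of poles over unmarked zeros lies in a few bands, each stretched between just two marked points. In such a band
one primitive of $(z-\lambda)f''$, for a suitable $\lambda$, is small at both ends, and the argument principle then limits the excess.

Several ingredients have antecedents. Approximation of $f$ by linear functions is central to \cite{La03,La09,Ya}, and Koebe's theorems are applied to inverse branches of $f'$ in \cite{La14} and its predecessors.
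The principle that plane topology reduces many targets to two underlies the potential-theoretic method of Eremenko and Sodin \cite{ES}.

\section{Examples illustrating Theorems \ref{thm1} and \ref{thm2}}\label{exa}

A meromorphic function in the plane is a second derivative if and only if its Laurent series contain no terms of degree $-1$ or $-2$.
\vspace{.1in}

\noindent
\textbf{Example I.} For $f(z) = \tan z$ both $\overline N(r,f)$ and $N(r,1/f'')$ are asymptotic to $2r/\pi$, while $f'$ has no zeros.
\qed

\noindent
\textbf{Example II.} Let $\wp$ be the Weierstrass function with $(\wp')^2 = 4 \wp^3 - 1$. If $\wp(z_0)=0$ and $\omega^3 = 1$ then the differential equation gives
$\wp(z_0 + \omega u) = \omega \wp(z_0+u)$. The expansion of $\wp^{-3}$ about $z_0$ therefore involves only powers of $u^3$, and $f'' = \wp^{-3}$ defines a meromorphic function $f$ of order $2$.
Each period parallelogram contains two poles of $f$ and one zero of $f''$, of multiplicity $6$, so that $\overline N(r,f) \sim 2 \overline N(r,1/f'')$.
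\qed

\noindent
\textbf{Example III.} The following is an explicit example of a phenomenon found in \cite{La03}. Set
$$
f''(z) = \frac{\exp ( \frac14 \cos 2z )}{\sin^3 z} .
$$
For $m \in \Z$ this gives $f''(m\pi + u) = \pm e^{1/4} u^{-3} (1 + O(u^4))$, and so $f$ is meromorphic. Here $f''$ has no zeros, $\overline N(r,f) \sim 2r/\pi$ and $\log T(r,f) = O(r)$.
Since $f'''/f''$ has order $1$, the growth hypothesis of Theorem \ref{thm2} cannot be transferred to this logarithmic derivative.
\qed

\noindent
\textbf{Example IV.} Let $m \in \N$. There is a polynomial $P$ of degree at most $2$ such that $F(z) = (z^m-1)^{-3} \exp P(z^m)$ has no terms of degree $-1$ or $-2$ at $1$, and hence
at any pole. Then $f''=F$ defines a function of order at most $2m$ with $m$ poles, whose second derivative has no zeros.
On the other hand, $1/(z^m-1)$ has $m$ poles, and its second derivative has at most $m+1$ distinct zeros.
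\qed

\section{Preliminaries}

From now on $C$ denotes positive absolute constants, which may change from one occurrence to the next, and $D(a,R)$ is the open disc with centre $a$ and radius $R$.

\begin{lem}\label{lemprim}
If $h$ is analytic with $|h - 1| \leq \varepsilon$ on $D(w_0,R)$, then $e^w h(w)$ has a primitive $e^w h_1(w)$ with $|h_1 - 1| \leq 3 \varepsilon$ on $D(w_0,R/2)$.
\end{lem}
\textit{Proof.} Take $e^w h(w) - \int_{w_0 - R/2}^w e^u h'(u) \, du$. The segment of integration has length at most $R$, and on it $|e^u| \leq |e^w|$ and $|h'(u)| \leq 2\varepsilon/R$.
\qed

The next lemma is in the spirit of the complex Rolle theorem of \cite{KY}, but small values of $\beta$ contribute nothing to the bound.

\begin{lem}\label{lemode}
Let $\beta$ be continuous and complex-valued on a compact real interval. Let $u$ be a zero-free solution of $u' = 1 - (1+\beta) u$, with $|u| \leq 2$ at the left end-point.
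Then the net change in $\arg u$ has modulus at most $C(1+b)$, where $b$ is the integral of $|\beta|$ over $E = \{ |\beta| > 1/10 \}$.
\end{lem}
\textit{Proof.} On $F = \{ |u| > 2 \}$ the equation gives $(\log |u|)' \leq -1/2 + |\beta|$. Integrating the derivative of $\log^+ |u/2|$ yields $0 \leq -2|F|/5 + b$, and so
$\int_{E \cup F} |\beta| \leq 2b$. Next, $\vartheta = \arg u$ satisfies
$$
\vartheta' = - \frac{\sin \vartheta}{|u|} - {\rm Im} \, \beta .
$$
Wherever $\sin \vartheta \geq 1/2$, it follows that $\vartheta' \leq |\beta|$ on $E \cup F$ and $\vartheta' < 0$ off $E \cup F$. Thus $\vartheta$ makes at most $b$ upward crossings of intervals
$[\pi/6, 5\pi/6] + 2 \pi m$, $m \in \Z$. Downward crossings of the intervals where $\sin \vartheta \leq -1/2$ are estimated in the same way.
\qed

For the rest of this section $G$ is a non-constant meromorphic function on a compact Riemann surface $\Sigma$ of genus $0$. For $B \subseteq \Sigma$ let $P(B)$ be the number of distinct poles of $G$ in $B$,
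let $V(B)$ be the number of zeros of $dG$ in $B$, counting multiplicity, and define the \emph{excess} by
$$
\E(B) = P(B) - V(B).
$$
A simple polygonal arc in $\C$ will be called \emph{regular} if it contains no critical value of $G$, except possibly at its ends.

Suppose that a Jordan domain $B \subseteq \Sigma$ is bounded by two lifts of the same regular arc $\sigma$, both running from $v_1$ to $v_2$. Identifying points of these lifts which have the same image
produces a sphere $\widehat B$ with a seam. Since $B$ lies to the left of one lift and to the right of the other, $G$ induces a branched covering on $\widehat B$, unbranched at interior points of the seam.

\begin{lem}\label{lemglue}
Let this covering have degree $d$, and local degrees $m_1, m_2$ at $v_1, v_2$. Then:\\
(i) $\E(B) = m_1 + m_2 - d$;\\
(ii) each regular arc with the same ends as $\sigma$ has at least $\E(B)$ lifts joining $v_1$ to $v_2$ in $\widehat B$;\\
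(iii) if no lift of $\sigma$ joins $v_1$ to $v_2$ through $B$ then $\E(B) \leq 1$.
\end{lem}
\textit{Proof.} The Riemann-Hurwitz formula reads $(m_1 - 1) + (m_2-1) + V(B) + d - P(B) = 2d-2$, which is (i). Of the $d$ lifts of the arc in (ii), exactly $m_1$ start at $v_1$ and $m_2$ end at $v_2$, so (ii) follows.
In (iii) the seam is the only lift of $\sigma$ which does both.
\qed

Now fix a pole $\infty^*$ of $G$ and a set $\M \subseteq \Sigma$ of $N \geq 2$ marked points, none of which is a pole. A \emph{band} is a domain $B$ as above, containing no point of $\M \cup \{ \infty^* \}$,
for which $v_1, v_2 \in \M$ and the regular arc is $[p_1,a] \cup [a,p_2]$, where $p_\nu = G(v_\nu)$ and $p_1, a, p_2$ are not collinear.

\begin{lem}\label{lemplanar}
There is a family of at most $3N$ pairwise disjoint bands $B$ such that
$$
\E(\Sigma \setminus \M) \leq 12 N + \sum_B \E(B).
$$
\end{lem}
\textit{Proof.} Choose $a \in \C$ in general position with respect to $G(\M)$ and the critical values. Form a plane graph whose vertices are the points of $G^{-1}(a) \cup \M$, and whose edges are
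the lifts of $[a, G(v)]$ ending at $v$, for $v \in \M$. This graph is bipartite, and it is simple because different edges at a point of $G^{-1}(a)$ lead to different values of $G$.
The valency of $v \in \M$ is the local degree $m_v$ of $G$. If $G$ has degree $d$, the Riemann-Hurwitz formula gives
\begin{equation}\label{RH}
\E(\Sigma \setminus \M) = \sum_{v \in \M} m_v - d - N + 2 \leq \sum_{x \in G^{-1}(a)} ( {\rm val} \, x - 1).
\end{equation}
Suppose that the $x$ of valency at least $3$ carry $m$ edges in all. A simple bipartite plane graph has at most twice as many edges as vertices, and so $m \leq 2(N + m/3)$. These $x$ therefore contribute at most $6N$ to (\ref{RH}).

Each $x$ of valency $2$ determines an arc joining two different marked points. Call two such arcs parallel if they have the same ends and enclose no marked point in the plane $\Sigma \setminus \{ \infty^* \}$.
This is an equivalence relation. One arc from each class gives a loopless plane graph on $\M \cup \{ \infty^* \}$ in which every cycle of length $2$ has vertices on both sides, and by Euler's formula there are at most
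$3(N+1)-6$ classes. In a class with more than one member, the two outermost arcs bound a band containing the rest. An arc which meets this band belongs to the class, and so the bands are disjoint.

The $x$ of valency $2$ outside the bands number at most $6N$, and those of smaller valency contribute nothing positive. Finally, an $x$ in a band $B$ can be adjacent only to $v_1$ and $v_2$.
Since there is exactly one $a$-point on the seam of $\widehat B$, Lemma \ref{lemglue}(i) gives $\sum_{x \in B} ({\rm val} \, x - 1) = \E(B) - 1$.
\qed

\section{Poles in an admissible domain}

In this section and the next, $f$ is meromorphic in the plane, $g = f'$ and $f'' \not\equiv 0$.
Call a bounded Jordan domain $\Omega$ \emph{admissible with $s$ arcs} if $f''$ has no zeros or poles on $\partial \Omega$, and the positively oriented boundary consists of $s \geq 2$ consecutive smooth arcs,
each of one of the following kinds.

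(a) A \emph{flat} arc is one on which a continuous branch of $\arg dg$ has oscillation at most $1$.

(b) A \emph{spiral} arc has the form $\phi(J)$. Here $J$ is a directed line segment, not horizontal, and $\phi$ is analytic and univalent on $U = \{ t \in \C : {\rm dist} (t,J) < 40 \}$.
The set $\phi^{-1}(\Omega)$ is the part of $U$ strictly to the left of the directed line through $J$. Moreover, there is a polynomial $\ell$ with constant derivative $p$ such that
\begin{equation}\label{spiral}
g(\phi(t)) = p + e^t, \quad | f(\phi(t)) - \ell(\phi(t)) | \leq 2 | e^t \phi'(t) | \quad \hbox{for $t \in U$.}
\end{equation}
The sets $\phi(U)$ belonging to different spiral arcs are required to be disjoint.

\begin{prop}\label{prop1}
Let $\Omega$ be admissible with $s$ arcs and contain $P$ distinct poles of $f$. Mark any $q \geq 0$ of the distinct zeros of $f''$ in $\Omega$, and let $V$ be the sum of the multiplicities of the others. Then
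$$
P \leq V + C \sqrt{(s+q)V} + C(s+q).
$$
\end{prop}

The rest of the section is devoted to the proof. The first step is to extend $g$ from $\overline \Omega$ to a branched covering $G$ of the sphere, by attaching abstract pieces to $\partial \Omega$.

Call a spiral arc a \emph{valley} if ${\rm Im} \, t$ decreases along $J$, and a \emph{hill} otherwise. For a valley, $\Omega$ lies on the side of $J$ where ${\rm Re} \, t$ is larger. Attach to it the \emph{cone}
$$
\Delta = \{ t - x : t \in J, \, x \geq 0 \} \cup \{ v \}, \quad G = p + e^t, \quad G(v) = p ,
$$
in which the vertex $v$ corresponds to ${\rm Re} \, t = - \infty$. This gives a closed topological disc bounded by at most $2s$ arcs, whose ends will be called corners.
Each of these arcs is a hill or is flat, since the two horizontal sides of a cone are mapped to line segments.

To each hill attach $\{ t + x : t \in J, \, x \geq 0 \}$, again with $G = p+e^t$. To each flat arc, with image $\Gamma$, attach $\{ w + x \omega : w \in \Gamma, \, x \geq 0 \}$ with $G$ the identity, where $\omega$
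is the right-hand normal at one point of $\Gamma$; this direction is transversal to $\Gamma$ throughout. Two free rays now issue from each corner, and the gap between them is filled by a plane sector of angle in $(0, 2\pi]$, on which $G$ is the identity.

The resulting surface is a topological plane, on which $G$ tends to infinity at infinity. Adjacent pieces are mapped locally to opposite sides of their common boundary, and so outside $\Omega$ the map $G$ is a sense-preserving local homeomorphism except perhaps at the corners.
Adding a point $\infty^*$ gives a sphere $\Sigma$ on which $G$ is a finite branched covering, and $\Sigma$ is given the conformal structure which makes $G$ meromorphic.

Two features of this construction will be needed. First, for a cone $\Delta$ let $\Pi$ be the open horizontal strip spanned by $J$. Then $\Pi_0 = \Pi \cap ( \Delta \cup U )$ may be regarded as an open subset of $\Sigma$ on which $G = p+e^t$, and
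\begin{equation}\label{Pi}
\hbox{if $t \in \Delta$ and $D(t,40) \subseteq \Pi$ then $D(t,40) \subseteq \Pi_0$.}
\end{equation}
Second, the coordinate $z$ extends analytically from $\Omega$ to the parts $\Pi \cap \Delta \cap U$ of the cones, by $z = \phi(t)$, and by (b) it remains injective.

Let $\M$ consist of the corners and the $q$ marked zeros. Then $N \leq 2s+q$ and $\E(\Sigma \setminus \M) = P + 1 - V$. By Lemma \ref{lemplanar} and the Cauchy-Schwarz inequality, it suffices to show that every band satisfies
\begin{equation}\label{band}
\E(B) \leq C \left( 1 + \sqrt{V(B)} \right).
\end{equation}

Fix a band $B$, and assume that $\E = \E(B)$ exceeds a sufficiently large absolute constant. Replacing $f$ by $(f - p_1 z)/(p_2-p_1)$, and $G$ accordingly, merely translates the coordinates $t$.
Hence it may be assumed that $p_1 = 0$ and $p_2 = 1$. Suppose that ${\rm Im} \, a < 0$, the other case being symmetric. For $\pi/8 \leq \theta \leq \pi/6$ put
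$$
b = \frac{1 + i \tan \theta}2, \quad \sigma = [0,b] \cup [b,1] .
$$
Along $\sigma$ the modulus $|w|$ strictly increases and $|w-1|$ strictly decreases, and $|b| = |b-1| \leq 1/\sqrt 3$.
For each zero $c$ of $dG$ in $B$, let $\delta(c)$ be the distance from $\theta$ to the set of all values of $\arg G(c)$ and $- \arg (1 - G(c))$, omitting either if it is undefined.
The weight $\kappa(c) = 1 + \log^+ (1/\delta(c))$ has bounded mean with respect to $\theta$. Thus $\theta$ may be chosen so that $\sigma$ is regular and
\begin{equation}\label{weights}
\sum_c \kappa(c) \leq C V(B).
\end{equation}

The lifts of $\sigma$ to $\widehat B$ do not meet the interior of the seam. By Lemma \ref{lemglue}(ii), the number $n$ of lifts of $\sigma$ which join $v_1$ to $v_2$ through $B$ is at least $\E$.
Call these lifts \emph{links}, number them $\gamma_1, \ldots, \gamma_n$ in order across $B$, and let $W(j,l)$ be the subdomain of $B$ between $\gamma_j$ and $\gamma_l$. Then
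\begin{equation}\label{cells}
\E(W(j,l)) \leq l - j, \quad \E(W(1,n)) \geq \E - 1 .
\end{equation}
The first estimate comes from applying Lemma \ref{lemglue}(iii) to each $W(m,m+1)$, and the second from applying it on $\widehat B$ to the domain between $\gamma_n$ and $\gamma_1$ which contains the seam.

\begin{lem}\label{lemcross}
There is an absolute constant $K \in \N$ with the following property. If a branch of $\log G$ or $\log (G-1)$ describes a line segment of height at most $40$ along a path in $\Sigma \setminus \{ v_1, v_2 \}$,
then this path meets fewer than $K$ links.
\end{lem}
\textit{Proof.} Each of $\exp^{-1}(\sigma)$ and $\exp^{-1}(\sigma - 1)$ consists of the translates by $2 \pi i \Z$ of a horizontal half-line joined to a convex arc of height $\theta$.
The segment meets this set in a bounded number of components. By uniqueness of lifting, each component accounts for at most one link.
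\qed

\begin{lem}\label{lemwhere}
Each point of $W(3,n-2)$ lies in $\Omega$, or in $\Delta \cap \Pi$ for a cone $\Delta$ with vertex $v_1$ or $v_2$. Each $v_\nu$ is a marked zero of $f''$ or the vertex of a cone.
\end{lem}
\textit{Proof.} Suppose that the first assertion fails at some point. By the construction of $\Sigma$, this point is joined to $\infty^*$, or to the vertex of some other cone, by a path which avoids $v_1, v_2$
and is mapped by $G$ injectively into a straight line. The path leaves $\overline B$, and so meets three links, at points with distinct images on $\sigma$. Two of these images lie on the same segment of $\sigma$.
Between the corresponding points the path is a lift of part of $\sigma$, and so they lie on the same link, a contradiction.

If the second assertion fails then $v_\nu \in \partial \Omega$. Near $v_\nu$ the map $G$ is injective on $\Omega$, and also on the cone belonging to the other end of $B$, if there is one.
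At most two links in $W(3,n-2)$ could then end at $v_\nu$, whereas $n$ is large.
\qed

If $v_\nu$ is a marked zero, let $\ell_\nu$ be the linear Taylor polynomial of $f$ there. If it is the vertex of a cone $\Delta_\nu$, let $\ell_\nu$ be the polynomial in (\ref{spiral}).
Since $\ell_\nu' = p_\nu$, there is $\lambda \in \C$ with $\ell_1(\lambda) = \ell_2(\lambda)$. The key fact is that the meromorphic function
\begin{equation}\label{Hdef}
H(z) = (z - \lambda)(g(z) - p_\nu) - (f(z) - \ell_\nu(z)) = (z - \lambda) f'(z) - f(z) + \ell_\nu(\lambda)
\end{equation}
does not depend on $\nu$. It satisfies $H' = (z-\lambda) f''$. Write
\begin{equation}\label{udef}
u_\nu = \frac{H}{(z-\lambda)(g - p_\nu)} = 1 - \frac{f - \ell_\nu}{(z-\lambda)(g-p_\nu)} .
\end{equation}
At a marked zero $v_\nu$ of multiplicity $m \geq 1$, the value of $1 - u_\nu$ is $0$ or $1/(m+2)$. In this case let $\Delta_\nu \subseteq \Omega$ be a closed neighbourhood of $v_\nu$ bounded by a level curve of $|g - p_\nu|$.
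Take it so small that it contains no pole and no other zero of $f''$, and that $|g - p_\nu| \leq 1/4$ and $|u_\nu - 1| \leq 2/5$ on it.

\begin{lem}\label{lemcone}
Let $3 + 2K \leq j < l \leq n-2-2K$ and $\nu \in \{ 1, 2 \}$. Then each of $\gamma_j$, $\gamma_l$ meets $\Delta_\nu$ in a single arc issuing from $v_\nu$. The set $W(j,l) \cap \Delta_\nu$ is the part of $\Delta_\nu$ between these arcs,
and on it $|G - p_\nu| \leq 1/4$. If $\Delta_\nu$ is a cone, then $D(t,40) \subseteq \Pi_0$ for each $t \neq v_\nu$ in $\Delta_\nu \cap \overline{W(j,l)}$.
\end{lem}
\textit{Proof.} Only the case of a cone needs proof, and it may be assumed that $\nu = 1$. Starting from $t$, move horizontally far into the cone, and then vertically through a distance at most $40$.
By Lemma \ref{lemcross} this path stays in $W(3,n-2)$, and by Lemma \ref{lemwhere} it cannot reach a horizontal side of $\Delta_1$. The last assertion now follows from (\ref{Pi}).

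Suppose that $t$ lies on $\gamma_j$ or $\gamma_l$ and that $|e^t| \geq 1/4$. Then the remainder of this link, as far as $v_2$, lies in $D(t,40)$, where $G$ has no critical points. This is impossible, because $n \geq 2$ links end at $v_2$.
Hence each of the two links meets $\Delta_1 \setminus \{ v_1 \}$ in a horizontal half-line which ends on $J$ at a point where $|e^t| < 1/4$.

These half-lines divide the cone into three parts. The outer two contain the horizontal sides, and so are disjoint from $W(j,l)$. The middle one lies in $W(j,l)$, since by Lemma~\ref{lemwhere} all points of $W(j,l)$ near $v_1$ are in $\Delta_1$.
Because $J$ is straight, $|e^t| < 1/4$ on this middle part.
\qed

The extended coordinate $z$ takes the value $\lambda$ at most once. Remove at most one $W(m,m+1)$ from $W(3+2K, n-2-2K)$, together with the adjoining links, so as to exclude this point.
By (\ref{cells}), one of the remaining domains $W^* = W(j_0,l_0)$ satisfies
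$$
l_0 - j_0 \geq \E(W^*) \geq \E/3, \quad \hbox{$z \neq \lambda$ wherever $z$ is defined on $W^*$.}
$$
For $j_0 + K \leq j \leq l_0 - K$ let $\kappa_j$ be $1$ plus the sum of the $\kappa(c)$ over the zeros $c$ of $dG$ in $W(j-K,j+K)$.

\begin{lem}\label{lemkoebe}
Let $j_0 + K \leq j \leq l_0 - K$, and consider the subarc of $\gamma_j$ which runs from $\partial \Delta_\nu$ to the point over $b$. Parametrise it by $t = \log (g - p_\nu)$, which describes a horizontal segment.
Then $\beta = (z-\lambda)^{-1} dz/dt$ satisfies
$$
\int_{|\beta| > 1/10} |\beta| \, |dt| \leq C \kappa_j .
$$
\end{lem}
\textit{Proof.} Again take $\nu = 1$, with ${\rm Im} \, t = \theta$. Let $\rho(t)$ be the least of $40$, $\log (3/4) - {\rm Re} \, t$, and the distances from $t$ to the logarithms of the non-zero values $G(c)$, for $c$ as in the definition of $\kappa_j$.

Continue the branch $\psi$ of $G^{-1} \circ \exp$ determined by $\gamma_j$ along the radii of $D = D(t,\rho(t))$. Since $0 < |G| < 3/4$ during the continuation, Lemma \ref{lemcross} keeps $\psi$ in $W(j-K,j+K)$,
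and so no critical point is encountered. Thus $\psi$ is analytic on $D$. It avoids $\Delta_2$, by Lemma \ref{lemcone}, and if $\Delta_1$ is a cone then $\psi$ can enter it only across $J$, and so stays within distance less than $40$ of $J$.
By Lemma \ref{lemwhere}, $z \circ \psi$ is defined on $D$, and it omits $\lambda$.

Suppose that $\psi$ is not injective. Then $\psi(t' + 2 \pi i m) = \psi(t')$ for some $t'$ and some $m \in \N$. Since $G$ is locally injective at $\psi(t')$, this identity holds near $t'$, and hence on all of $D \cap (D - 2\pi i m)$, a convex set containing $t - \pi i m$.
The image under $\psi$ of $[t - \pi i m, t + \pi i m]$ is then a closed level curve of $|G|$ in $B$, free of critical points. Since $|G|$ is strictly monotone on $\gamma_j$, this curve meets $\gamma_j$ exactly once, and does so transversally.
This is impossible, because $\gamma_j$ separates $B$.

Koebe's quarter theorem now gives $|\beta| \leq 4/\rho(t)$, so that it is enough to integrate $4/\rho(t)$ over the set where $\rho(t) < 40$. The term $\log (3/4) - {\rm Re} \, t$ is at least $1/4$ and contributes at most $C$. Each $c$ contributes at most
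$$
\int_{-40}^{40} \frac{4 \, dx}{\sqrt{x^2 + \delta(c)^2}} \leq C \kappa(c).
$$
\qed

By (\ref{weights}), the sum of the $\kappa_j - 1$ is at most $CV(B)$. Hence there exist integers $j \in [j_0 + K, j_0 + \E/10]$ and $l \in [l_0 - \E/10, l_0 - K]$ for which, using (\ref{cells}),
\begin{equation}\label{choice}
\kappa_j + \kappa_l \leq C \left( 1 + \frac{V(B)}{\E} \right), \quad \E(W(j,l)) \geq \frac{\E}3 - \frac{\E}5 > \frac{\E}8 .
\end{equation}
Let $Q = W(j,l) \setminus (\Delta_1 \cup \Delta_2)$. This is a Jordan domain in $\Omega$, with $\overline Q \subseteq W^*$ and $\E(Q) = \E(W(j,l))$. It has six analytic sides: four subarcs as in Lemma \ref{lemkoebe}, and two end arcs on $\partial \Delta_1$ and $\partial \Delta_2$.
Along each side $t = \log (g - p_\nu)$ describes a line segment, for the appropriate $\nu$.

On the end arcs $|u_\nu - 1| \leq 2/5$. This has been arranged already for a marked zero. For a cone, Lemmas \ref{lemcone} and \ref{lemcross} show that $D(t,40) \subseteq \Pi_0 \cap W^*$ for each $t$ on the end arc.
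Thus $\phi$ omits $\lambda$ on $D(t,40)$, and (\ref{spiral}), (\ref{udef}) and Koebe's theorem give $|u_\nu - 1| \leq 2 |\phi'/(\phi - \lambda)| \leq 1/5$.

Add a small constant to $H$, so that $H$ has no zeros on $\partial Q$, and continue to define $u_\nu$ by the first equation of (\ref{udef}). It may be assumed that $|u_\nu - 1| \leq 1/2$ on the end arcs.
On each side $dH/dt = (z-\lambda) e^t$, which gives
\begin{equation}\label{ode}
\frac{H}{H'} = u_\nu \, \frac{dz}{dt}, \quad \frac{d u_\nu}{dt} = 1 - (1 + \beta) u_\nu , \quad \beta = \frac1{z-\lambda} \, \frac{dz}{dt} .
\end{equation}
The changes in $\arg dz/dt$ along the six sides are those of the tangent direction. Their sum is $2 \pi$ less the six exterior angles, and so is at most $8 \pi$. The change in $\arg u_\nu$ is bounded on the end arcs,
and on the other sides it has modulus at most $C \kappa_j$ or $C \kappa_l$, by Lemmas \ref{lemode} and \ref{lemkoebe}.

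On the other hand, $H/H'$ vanishes at every pole of $f$, and has at most $V(Q)$ poles in $Q$, counting multiplicity, because $H' = (z-\lambda) f''$. The argument principle, (\ref{ode}) and (\ref{choice}) therefore yield
$$
\frac{\E}8 \leq \E(Q) \leq C ( \kappa_j + \kappa_l ) \leq C \left( 1 + \frac{V(B)}{\E} \right) .
$$
This proves (\ref{band}), and with it Proposition \ref{prop1}.
\qed

\section{Estimates needed for Theorems \ref{thm1} and \ref{thm2}}

The next task is to deform a circle into the boundary of an admissible domain with few arcs. Set
$$
A(z) = 1 + \frac{z f'''(z)}{f''(z)} .
$$
Given $L \in \N$, let $Z$ be the set of $\zeta \in \C$ for which $A(e^\zeta) \in \{ i, 2i, 4i, \ldots, 2^{L+2} i \}$, and write
$$
d(\zeta) = \min \{ 1, {\rm dist}(\zeta, Z) \}, \quad s(y) = \int_0^{2 \pi} \frac{d \theta}{d(y + i \theta)} .
$$

\begin{lem}\label{lemcircle}
If $|A(z)| \leq 2^L$ for $|z| = e^y$ then, for every $M \in \N$,
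\begin{equation}\label{unint}
\overline n(e^y, f) \leq \left( 1 + \frac CM \right) n_M(e^y, 1/f'') + C M s(y).
\end{equation}
\end{lem}
\textit{Proof.} It may be assumed that $s(y) < \infty$, so that the Lipschitz function $d$ is positive on ${\rm Re} \, \zeta = y$. Fix a small absolute constant $\eta > 0$.
Let ${\rm Re} \, \zeta_0 = y$ and $a_0 = A(e^{\zeta_0})$, and take the least integer $j \geq 0$ with $|a_0| \leq 2^j$. Then $2^{-j} A(e^\zeta)$ omits $i, 2i, 4i$ on $D(\zeta_0, d(\zeta_0))$.
By Montel's theorem there is $c \in (0,\eta)$, depending only on $\eta$, such that
$$
|A(e^\zeta) - a_0| \leq \eta (1 + |a_0|) \quad \hbox{on} \quad D(\zeta_0, \rho), \quad \rho = c \, d(\zeta_0).
$$
On this disc $f''(e^\zeta)$ has no zeros or poles. Regarding $f$ and $g$ as functions of $\zeta = \log z$, write $dg/d\zeta = e^w$, so that $dw/d\zeta = A(e^\zeta)$.

Divide $[y, y + 2 \pi i]$ into consecutive segments $\Gamma$, each of length $|\Gamma| = \rho/100$, where $\zeta_0$ is its initial point; the last may be shorter. There are at most $Cs(y)$ of them.
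If $|a_0| \, |\Gamma| \leq 1000$ then $w$ has total variation at most $C$ on $\Gamma$, and $\exp \Gamma$ splits into at most $C$ flat arcs.

Suppose instead that $|a_0| \, |\Gamma| > 1000$. Then $dw/d\zeta = a_0 (1 + O(\eta))$, and so $w$ is univalent on $D(\zeta_0,\rho)$, with image containing $D(w(\zeta_0), |a_0| \rho/2)$.
Apply Lemma \ref{lemprim} in the variable $w$, first to $dg/dw = e^w \, d\zeta/dw$ and then to $d(f - pz)/dw = (g-p) e^\zeta \, d\zeta/dw$.
This gives $p \in \C$ and a polynomial $\ell$ with $\ell' = p$ such that, on $D(\zeta_0, \rho/10)$,
$$
g - p = a_0^{-1} e^w (1 + O(\eta)), \quad f - \ell = a_0^{-2} e^{\zeta_0} e^w (1 + O(\eta)).
$$
On the same disc $t = \log (g-p)$ has $dt/d\zeta = a_0(1 + O(\eta))$ and is univalent. Let $\zeta(t)$ be its inverse; then $\phi(t) = \exp \zeta(t)$ satisfies (\ref{spiral}).

Let $J_0$ be the segment joining the images under $t$ of the ends of $\Gamma$, and replace $\Gamma$ by $\zeta(J_0)$. The tangent to this arc is within $O(\eta)$ of the vertical, and so the arc is a graph over the same interval of ${\rm Im} \, \zeta$ as $\Gamma$.
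The length of $J_0$ exceeds $900$. Remove a piece of length $100$ from each end, leaving a segment $J$. Since $dg = e^t dt$, the removed pieces give $200$ flat arcs, and $\phi(J)$ is flat if $J$ is horizontal.
Because $|a_0| \rho \geq 10^5$, the function $\zeta(t)$ is defined on the $40$-neighbourhood $U$ of $J$, and $\zeta(U)$ lies in the open horizontal strip spanned by $\Gamma$.

After these replacements the exponential image of the curve bounds a starlike Jordan domain $\Omega$, which contains the same zeros and poles of $f''$ as $D(0,e^y)$.
The sets $\phi(U)$ lie in disjoint sectors, and each meets $\partial \Omega$ exactly in $\phi(U \cap J_0)$. Thus each non-horizontal $J$ gives a spiral arc, and $\Omega$ is admissible with $s \leq Cs(y)$ arcs.

Apply Proposition \ref{prop1}, marking the zeros of multiplicity greater than $M$. Then $n_M(e^y,1/f'') = V + Mq$, and (\ref{unint}) follows from the inequality $C \sqrt{(s+q)V} \leq C^2 V/M + M(s+q)/4$.
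\qed

\begin{lem}\label{lemlog}
Let $X$ be large, let $\Lambda \geq \log X + \log^+ T(e^X, f'')$, and set $X' = X - e^{-\Lambda}$. Then $\overline n(e^{X'},f) \leq C e^{2 \Lambda}$, and there is a set $E$ of measure at most $e^{-3\Lambda}$ such that
$$
|A(z)| \leq e^{10 \Lambda} \quad \hbox{for} \quad \log |z| \in [0,X'] \setminus E .
$$
\end{lem}
\textit{Proof.} Let $R = \exp (X - e^{-\Lambda}/2)$. By the first fundamental theorem, the zeros and poles $c_j$ of $f''$ in $|z| \leq R$, repeated according to multiplicity, number at most $Ce^{2\Lambda}$.
Let $E$ consist of the real numbers within $e^{-6 \Lambda}$ of some $\log |c_j|$. For $z$ as in the statement, the differentiated Poisson-Jensen formula \cite{Hay2} gives
$$
\left| \frac{z f'''(z)}{f''(z)} \right| \leq \frac{2R|z|}{(R-|z|)^2} \left( m(R,f'') + m(R,1/f'') \right) + \sum_j \frac{2|z|}{|z - c_j|} \leq C e^{3 \Lambda} + C e^{8 \Lambda} .
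$$
\qed

With $X$ and $\Lambda$ as in Lemma \ref{lemlog}, take $L$ to be the least integer exceeding $15 \Lambda$. Then (\ref{unint}) holds for all $y \in [0,X'] \setminus E$.
Let $n^*(x)$ be the number of points of $\exp Z$ in $|z| \leq e^x$.

\begin{lem}\label{lemmean}
For real $x$ and $h > 0$,
\begin{equation}\label{nstar}
\int_{-\infty}^x n^*(y) \, dy \leq C \Lambda ( T(e^x, A) + 1)
\end{equation}
and
\begin{equation}\label{smean}
\int_x^{x+h} s(y) \, dy \leq C(1+h) + C \sqrt{h \, n^*(x+2h)} .
\end{equation}
\end{lem}
\textit{Proof.} Since $A(0)$ is an integer, each value $c = 2^j i$ has $|A(0) - c| \geq |c| \geq 1$. Jensen's formula gives $N(r, 1/(A-c)) \leq T(r,A) + \log 2$, and summing over $j$ yields (\ref{nstar}).

Next, let $Z'$ be the part of $Z$ in ${\rm Re} \, \zeta \leq x+2h$. On the rectangle $[x,x+h] \times [0,2\pi]$ the function $1/d$ is at most $1 + 1/h + 1/{\rm dist}(\zeta,Z')$.
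The last term exceeds $u>0$ on a subset of area at most $\min \{ 2 \pi h, \, \pi n^*(x+2h)/u^2 \}$, and integration with respect to $u$ gives (\ref{smean}).
\qed

\section{Proof of Theorem \ref{thm1}}

The function $f^{(k-2)}$ has the same distinct poles as $f$, and its characteristic is $O(T(r,f))$ outside a set of finite measure. Hence it may be assumed that $k=2$. For large $r$ put
$$
\Lambda = 3 \log T(r,f), \quad X = \log r + \Lambda^{-2} .
$$
The Borel-Nevanlinna growth lemma \cite[Ch. 3]{GO} states that a continuous non-decreasing function $\Phi \geq e$ satisfies $\Phi(x + (\log \Phi(x))^{-2}) \leq 2 \Phi(x)$ outside a set of finite measure.
Apply this to $e + T(e^x,f'')$ and $e + T(e^x,A)$, and use the lemma of the logarithmic derivative. For $r$ outside a set of finite logarithmic measure it follows that
$$
T(e^X, f'') = O(T(r,f)), \quad T(e^X,A) \leq 2 T(r,A) + e
$$
and
\begin{equation}\label{TA}
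T(r,A) \leq \overline N(r,f) + \overline N(r,1/f'') + O(S(r)) .
\end{equation}
For large such $r$ the hypotheses of Lemma \ref{lemlog} are satisfied, since $\log r = o(T(r,f))$, and $\log r \leq X'$.

Set $h_j = \frac14 \Lambda^{-2} (5/4)^j$ for $j \geq 0$. The intervals $[X - 5h_j, X - 4h_j]$ cover $(-\infty, \log r]$. The number $m$ of them which meet $[0, \log r]$ is $O(\log \log (rT(r,f)))$,
and these have total length $O(\log r)$. Since the intervals $[X - 3h_j, X - 2h_j]$ have bounded overlap, (\ref{nstar}) gives
$$
\sum_j h_j \, n^*(X - 3h_j) \leq C \int_{-\infty}^X n^*(y) \, dy \leq C \Lambda (T(r,A) + 1).
$$
Because $m \Lambda = O(S(r))$, the estimate (\ref{smean}) and the Cauchy-Schwarz inequality lead to
$$
\int_0^{\log r} s(y) \, dy = O \left( S(r) + \sqrt{S(r) T(r,A)} \right) .
$$
Now integrate (\ref{unint}) over $[0, \log r] \setminus E$. The integral of $\overline n(e^y,f)$ over $[0,\log r] \cap E$ is $O(1)$, by Lemma \ref{lemlog}. Thus, uniformly in $M$,
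\begin{eqnarray*}
\overline N(r,f) &\leq& \left( 1 + \frac CM \right) N_M(r,1/f'') + O \left( M S(r) + M \sqrt{S(r) T(r,A)} \right) \\
&\leq& \left( 1 + \frac CM \right) N_M(r,1/f'') + \frac{T(r,A)}{2M} + O(M^3 S(r)) .
\end{eqnarray*}
Substitute (\ref{TA}) and transfer the term $\overline N(r,f)/(2M)$ to the left side. Since $\overline N \leq N_M$ and $(1 - 1/(2M))^{-1} \leq 1 + 1/M$, the result is (\ref{main}).
\qed

\section{Proof of Theorem \ref{thm2}}

Differentiation does not increase the lower order, and so it may again be assumed that $k=2$. There are arbitrarily large $X$ for which Lemma \ref{lemlog} applies with $\Lambda = (\mu + 1) X$. For such $X$ write
$$
Y = X - 1, \quad n_0 = n + \mu + 1, \quad \Phi(x) = n_0 + \overline n(e^x, f).
$$
The function $(Y-x)^2 \Phi(x)$ is upper semi-continuous. Choose $x \in [Y/2,Y]$ at which it attains its maximum over this interval, and set $h = (Y-x)/8$. Then
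\begin{equation}\label{peak}
256 \, h^2 \Phi(x) \geq Y^2 \Phi(Y/2), \quad \Phi(x + 4h) \leq 4 \Phi(x) .
\end{equation}
Since $\Phi(x) \leq Ce^{2\Lambda}$, the first of these gives $h \geq e^{-\Lambda}$, so that $E$ has measure at most $h/2$.

Take $y \in [x+3h, x+4h] \setminus E$. The poles of $A$ are simple and occur at zeros and poles of $f''$. Hence Lemma \ref{lemlog} and (\ref{peak}) yield, for large $X$,
$$
T(e^y, A) \leq 10 \Lambda + y \, (n + \overline n(e^y,f)) + O(1) \leq C X \Phi(x) .
$$
It now follows from (\ref{nstar}) that $h \, n^*(x+2h) \leq C n_0 X^2 \Phi(x)$. Integrating (\ref{unint}), with $M=1$, over $[x,x+h] \setminus E$ and using (\ref{smean}) gives
$$
h \Phi(x) \leq C n_0 h + C(1+h) + C X \sqrt{n_0 \Phi(x)} \leq C X \sqrt{n_0 \Phi(x)} ,
$$
because $h \leq X$ and $\Phi(x) \geq n_0 \geq 1$. Therefore $h^2 \Phi(x) \leq C n_0 X^2$, and (\ref{peak}) shows that $\Phi(Y/2) \leq C n_0$.
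As $X$ may be arbitrarily large, $f$ has at most $C(n + \mu + 1)$ distinct poles. Finally, $f''$ has finite lower order and finitely many zeros and poles, and so has the form $Re^P$.
\qed

\end{document}
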